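\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all,cmtip]{xy}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Fil}{Fil}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\II}{\mathcal I}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\LL}{\mathbf L}
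\newcommand{\RR}{\mathbf R}

\title[Positivity at singular points]
{Positivity of Serre's intersection numbers at ordinary double points
and other homogeneous singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Serre's intersection conjectures are now known for regular local rings,
and they are false for singular rings in general. We prove them for
ordinary double points of every dimension and characteristic when both
modules have finite projective dimension. In even dimension it suffices
that one of them does. This is a case of a theorem on local rings whose
projective tangent cone is smooth with nef tangent bundle. The main tool
is a logarithmic form of Gabber's alteration argument.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(R,\m,k)$ is a Noetherian local ring of dimension $d\ge1$.
Call a pair $(M,N)$ of nonzero finite $R$-modules \emph{admissible} if
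$M$ has finite projective dimension and $\ell(M\otimes_RN)<\infty$.
For such a pair put $a=\dim M$, $b=\dim N$ and
\[
 \chi^R(M,N)=\sum_i(-1)^i\ell\bigl(\Tor_i^R(M,N)\bigr).
\]
We are concerned with the following three properties.
\[
\begin{aligned}
 &a+b\le d, &&\text{(dimension inequality)}\\
 &a+b<d\ \Longrightarrow\ \chi^R(M,N)=0, &&\text{(vanishing)}\\
 &a+b=d\ \Longrightarrow\ \chi^R(M,N)>0. &&\text{(positivity)}
\end{aligned}
\]

All three hold for regular $R$. The first is due to Serre \cite{Serre},
who also established the others except in the ramified case. There,
vanishing is a theorem of Roberts \cite{Roberts} and Gillet--Soul\'e
\cite{GS}, and nonnegativity is a theorem of Gabber \cite{Berthelot}.
Positivity was obtained by OpenAI \cite{OpenAI}, with further proofs by
Ma \cite{MaShort} and Lau \cite{Lau}.

Peskine and Szpiro \cite{PS} proved the three properties without
regularity when $R$, $M$ and $N$ are all graded. Outside the graded case
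they can fail. Dutta, Hochster and McLaughlin \cite{DHM} found a negative
multiplicity on the threefold $xy=zw$. Ma \cite{MaPS} disproved the
dimension inequality, and KC \cite{KC} showed that each property can
fail even if both modules have finite projective dimension. There are
positive results on the dimension inequality for hypersurfaces
\cite{Hochster} and on vanishing \cite{Roberts,GS,Kurano}. Much less is
known about positivity.

\subsection*{Positivity on singular rings}

Let $X=\Proj\gr_\m R$ be the projective tangent cone, and write $e(-)$
for Hilbert--Samuel multiplicity. We say that $R$ is an \emph{ordinary
double point} if $(X,\OO(1))$ is a smooth quadric of positive dimension
with its hyperplane bundle. Nothing is assumed about the characteristic
or the ramification of $R$.

Let $R(-j)$ be $R$ with the filtration $\Fil^n=\m^{n-j}$. A \emph{strict
resolution} of $M$ is a finite resolution by finite sums of modules
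$R(-j)$, with filtered differentials, whose associated graded complex is
exact in positive degrees. For instance, if $R$ is the local ring at the
vertex of a standard graded $k$-algebra, then every graded module of
finite projective dimension gives an $R$-module with a strict resolution.

\begin{theorem}\label{thm:odp}
Let $(M,N)$ be an admissible pair over an ordinary double point $R$.
Then $a+b\le d$. Suppose that $d$ is even, or that $N$ has finite
projective dimension, or that $M$ has a strict resolution. Then
$\chi^R(M,N)=0$ if $a+b<d$, and $\chi^R(M,N)\ge e(M)e(N)/2$ if $a+b=d$.
\end{theorem}

By \cite{DHM}, the extra hypothesis in odd dimension cannot be dropped.
Theorem~\ref{thm:odp} follows from a result on all rings that satisfy
the condition
\begin{equation}\label{eq:nef}
 X\text{ is smooth and geometrically connected over $k$,
 and $T_X$ is nef.}
\end{equation}
Flag varieties $G/P$ and abelian varieties are examples of such $X$.
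Let $K(X)$ be the quotient of $K_0(X_{\bar k})\otimes\QQ$ by the radical
of the form $(\alpha,\beta)\mapsto\chi_X(\alpha\beta)$. Put
$t=[\OO(1)]-1$ and $\Lambda=\QQ[t]\subseteq K(X)$. A finite graded
$\gr_\m R$-module defines a sheaf on $X$, hence a class in $K(X)$.

\begin{theorem}\label{thm:main}
Let $R$ satisfy \eqref{eq:nef} and let $(M,N)$ be admissible. Assume
that
\begin{enumerate}
\item[(a)] the class $[\gr_\m N]$ lies in $\Lambda$, or
\item[(b)] $M$ has a strict resolution.
\end{enumerate}
Then $a+b\le d$, we have $\chi^R(M,N)=0$ if $a+b<d$, and
\[
 \chi^R(M,N)\ge\frac{e(M)\,e(N)}{e(R)}\qquad\text{if }a+b=d.
\]
\end{theorem}

Condition (a) is automatic if $X$ is a projective space, a quadric of
odd dimension, or the adjoint fivefold of $G_2$, in any projective
embedding, since all even Betti numbers of these varieties are one.
Case (b) shows that over the cone on a flag variety, the theorem of
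Peskine--Szpiro needs a grading only on $M$. For regular $R$ the bound
is the one that Serre proved in equal characteristic and Skalit
\cite{Skalit} in the unramified case. Our subject is the singular case,
and positivity for regular rings is not used in the proof.

\begin{proof}[Sketch of proof]
The blowup $B$ of $\m$ is regular with exceptional divisor $X$. Pulling
back a resolution of $M$ expresses $\chi^R(M,N)$ as a term computed in
$K(X)$ plus the intersection number of two strict transforms on $B$.
Under (a) or (b) the first term is the asserted bound. So we must show
that subvarieties $Y,Z\not\subseteq X$ of complementary dimension
intersect nonnegatively, although the normal bundle of $X$ is negative.

Take a regular alteration $Z'\to Z$ on which $X$ becomes a normal
crossings divisor $\sum m_iD_i$. If $\tau=0$ defines $X$, we embed $Z'$
in a flat $B$-scheme $W$ with local equation
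\[
 \tau=(\text{unit})\cdot s_1^{m_1}\cdots s_r^{m_r},
\]
so that $s_i$ cuts out $D_i$. The direction normal to $X$ is then
absorbed by $Z'$, and the normal bundle of $Z'$ in $W$ is nef on every
$D_i$. Deformation to the normal cone finishes the argument.
\end{proof}

The use of an alteration and its normal cone is Gabber's, and our
starting point was its treatment in \cite{Lau}. The scheme $W$ imitates
the exact embeddings of logarithmic geometry \cite{Kato}. For regular
$R$, the blowup formula goes back to \cite[\S12.4]{Fulton}, and
nonnegativity on the blowup was conjectured and partly proved by Dutta
\cite{Dutta}. The comparison of perfect complexes on a cone with classes
on $X$ follows Roberts--Srinivas \cite{RS} and Kurano \cite{Kurano}.

These results fall short of characterizing the local rings that satisfy
Serre's conjectures. Condition \eqref{eq:nef} is restrictive, and in
particular it excludes nonisolated singularities.

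\subsection*{AI disclosure}
This note, including its proofs, was written by an AI system.

\section{Preliminaries on Euler characteristics}

Let $W$ be a separated $R$-scheme of finite type. Consider two bounded
complexes on $W$ with coherent cohomology, one of them perfect, whose
supports meet in a proper subscheme of the closed fiber. We write
$\chi_W(-,-)$ for the alternating sum of the lengths of the
hypercohomology modules of their derived tensor product. It is additive
in each argument.

Nef vector bundles on projective schemes over a field are stable under
pullback, quotients and extensions, and nefness can be tested on
irreducible components \cite[\S\S6.1--6.2]{Lazarsfeld}.

\begin{proposition}\label{prop:cone}
Assume that $k$ is algebraically closed. Let $Z\to W$ be a regular
closed immersion of codimension $c$, where $Z$ is projective over $R$
with reduced closed fiber $D$. Suppose that the normal bundle $E$ is nef
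on $D$. Let $Y\subseteq W$ be a closed subscheme such that
$Y\cap Z\subseteq D$ as sets and $\dim\OO_{Y,z}\le c$ for all
$z\in Y\cap Z$. Then $\chi_W(\OO_Y,\OO_Z)\ge0$. Equality holds if all
these dimensions are less than $c$.
\end{proposition}

\begin{proof}
Let $\II$ be the ideal of $Z$. Deformation to the normal cone gives
\[
 \chi_W(\OO_Y,\OO_Z)=\chi_E(\gr_\II\OO_Y,\OO_Z);
\]
see \cite[\S6.1.4]{Berthelot} or \cite[\S4.1]{Lau}. The support of
$\gr_\II\OO_Y$ has dimension $\sup_z\dim\OO_{Y,z}$ by
\cite[Theorem~4.5.6]{BH}, and this sheaf is killed by a power of the
ideal of $D$. Filtering by the powers of that ideal, we are reduced to a
graded coherent sheaf $\GG$ on $E|_D$ with $\dim\Supp\GG\le c$.

Let $o$ be the zero section of $E|_D$, and let $[\GG]_c$ be the
$c$-dimensional cycle of $\GG$. The Riemann--Roch class of $\GG$ is
$[\GG]_c$ plus cycles of smaller dimension, and the Gysin map $o^!$
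kills the latter. Hence \cite[Theorem~18.3]{Fulton} gives
\[
 \chi(D,\LL o^*\GG)=\deg o^![\GG]_c.
\]
This is zero if $\dim\Supp\GG<c$. In general $[\GG]_c$ is a nonnegative
sum of irreducible cones, because $\GG$ is graded. A $c$-dimensional
cone $C$ in a nef bundle of rank $c$ satisfies $\deg o^![C]\ge0$ by the
theorem of Fulton--Lazarsfeld \cite[\S8.2]{Lazarsfeld}.
\end{proof}

\begin{lemma}\label{lem:lambda}
Let $R$ satisfy \eqref{eq:nef}. The form $\chi_X(\alpha\beta)$ is
nondegenerate on $\Lambda$. Let $L$ be a finite $R$-module of dimension
$s\ge1$ with an $\m$-stable filtration. Then
\begin{equation}\label{eq:hilbert}
 \chi_X(t^{s-1}[\gr L])=e(L),\qquad
 \chi_X(t^j[\gr L])=0\quad(j\ge s),
\end{equation}
and the orthogonal projection of $[\gr L]$ to $\Lambda$ lies in
\[
 \frac{e(L)}{e(R)}\,t^{d-s}+t^{d-s+1}\Lambda.
\]
\end{lemma}

\begin{proof}
The number $\chi_X(t^j[\gr L])$ is the $j$-th difference at zero of the
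Hilbert polynomial of $\gr L$, which proves \eqref{eq:hilbert}. In
particular $\chi_X(t^{d-1})=e(R)$. Moreover $t^d=0$ since $\dim X=d-1$.
If $0\ne\lambda\in\Lambda$ has lowest term $ct^l$, then
$\chi_X(t^j\lambda)$ equals $c\,e(R)$ for $j=d-1-l$ and is zero for
larger $j$. This gives nondegeneracy, and comparison with
\eqref{eq:hilbert} gives the last assertion.
\end{proof}

\section{Approximation}

We call a local ring \emph{geometric} if it is essentially of finite
type over a field or a complete discrete valuation ring. De Jong's
theorem is available for such rings. We need a reduction to this case
that keeps the tangent cones.

\begin{lemma}\label{lem:approx}
Let $R$ be complete with algebraically closed residue field. Let $(M,N)$
be admissible, let $F$ be a finite free resolution of $M$, and let
$n\ge1$. There exist a geometric local ring $(R',\m',k)$, an admissible
pair $(M',N')$ over $R'$, and a finite free resolution $F'$ of $M'$ such
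that the following hold.
\begin{enumerate}
\item There is an isomorphism $R'/\m'^n\cong R/\m^n$ under which $F'$
and $F$ have the same matrices.
\item Compatibly with this, $\gr R'\cong\gr R$, $\gr M'\cong\gr M$ and
$\gr N'\cong\gr N$ for the adic filtrations.
\item $\chi^{R'}(M',N')=\chi^R(M,N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $R=S/I$, where $(S,\n)$ is a power series ring $V[[x]]$ in
finitely many variables over $V=k$ or $V=W(k)$. We use two facts about a
bounded complex $T$ of finite free $S$-modules in nonnegative degrees.
Let $T'$ be a complex with the same terms whose differential is
congruent to that of $T$ modulo a sufficiently high power of $\n$. If
$T$ is exact in positive degrees, then so is $T'$, and
$\gr H_0(T')=\gr H_0(T)$ as quotients of $\gr T_0$ \cite[\S3]{CdJ}. If
the homology of $T$ has finite length, then $H_i(T')$ and $H_i(T)$ have
the same length for all $i$ \cite{Eisenbud}.

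Lift the matrices of $F$ to maps $\delta\colon G_i\to G_{i-1}$ of free
$S$-modules. For $L\in\{R,N\}$ choose a finite $S$-free resolution
$P^L$, with $P^R_0=S$. Successive lifting along $P^L$, as in
\cite{Wall}, gives a differential $\partial=\sum_{r\ge0}\partial_r$ on
$T^L=G\otimes_SP^L$. Here $\partial_r$ has bidegree $(-r,r-1)$, the map
$\partial_0$ is the differential of $P^L$ up to sign, and
$\partial_1=\delta\otimes1$ on $G\otimes P^L_0$. The filtration by the
degree in $G$ shows that $T^L$ is quasi-isomorphic to $F\otimes_RL$.
Choose also matrices expressing that $IP_0^N$ lies in the image of
$P^N_1$.

The identities just listed, including $\partial^2=0$, form a finite
system of polynomial equations in the matrix entries. Artin
approximation \cite{Artin} gives a solution, arbitrarily close to the
given one, over the henselization of $V[x]$ at the preimage of $\n$.
This solution is defined over a geometric local ring $S'$ with
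completion $S$. By faithful flatness the two facts above apply to it.

Thus the approximations of $P^R$ and $P^N$ resolve a quotient ring $R'$
of $S'$ and an $R'$-module $N'$, with unchanged associated graded
objects. The approximations of $T^R$ and $T^N$ are quasi-isomorphic to
$F'$ and $F'\otimes_{R'}N'$, where $F'$ is the free $R'$-complex defined
by the approximation of $\delta$. The first fact, applied to $T^R$,
shows that $F'$ resolves a module $M'$ with $\gr M'\cong\gr M$. The
second, applied to $T^N$, shows that $(M',N')$ is admissible and gives
(3).
\end{proof}

\section{A logarithmic form of Gabber's method}

Let $R$ satisfy \eqref{eq:nef}. Let $\pi\colon B\to\Spec R$ be the
blowup of $\m$, and let $i\colon X\to B$ be the exceptional divisor, so
that $\OO_B(-X)=\OO(1)$. The scheme $B$ is regular and integral, because
$X$ is a connected regular Cartier divisor that contains all closed
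points of $B$.

In this section $R$ is geometric and $k$ is algebraically closed. By the
dimension formula, an integral projective $R$-scheme has the same local
dimension at all its closed points, and alterations preserve this
dimension.

\begin{theorem}\label{thm:blowup}
Let $Y,Z\subseteq B$ be integral closed subschemes with
$Y\cap Z\subseteq X$ as sets.
\begin{enumerate}
\item If $\dim Y+\dim Z<d$, then $\chi_B(\OO_Y,\OO_Z)=0$.
\item If $\dim Y+\dim Z=d$ and $Z\not\subseteq X$, then
$\chi_B(\OO_Y,\OO_Z)\ge0$.
\end{enumerate}
\end{theorem}

\subsection{The alteration and its ambient space}\label{ss:W}

Assume that $Z\not\subseteq X$. After spreading out,
\cite[Theorems~4.1 and~6.5]{deJong} give an alteration $Z'\to Z$ such
that $Z'$ is regular, integral and projective over $R$, and such that
the composite $g\colon Z'\to B$ satisfies
\[
 g^*X=m_1D_1+\dots+m_rD_r,\qquad m_i\ge1,
\]
where $D=\bigcup D_i$ is a strict normal crossings divisor. Since $D$ is
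the reduced closed fiber of $Z'$, we have $r\ge1$, and each $D_i$ is
smooth and projective over $k$.

Choose a very ample line bundle $A$ on $Z'$ such that all $A(D_i)$ are
globally generated. These bundles and $g$ define a closed immersion
\[
 Z'\longrightarrow P=B\times\PP^{n_0}\times\dots\times\PP^{n_r},
\]
and each $\OO(D_i)=A(D_i)\otimes A^{-1}$ is the restriction of a line
bundle $L_i$ on $P$. Let $U\to P$ be the scheme that parametrizes
sections $s_i$ of $L_i$ for $1\le i\le r$ together with an isomorphism
\[
 \varphi\colon L_1^{m_1}\otimes\dots\otimes L_r^{m_r}
 \xrightarrow{\ \sim\ }\OO_B(X)|_P.
\]
It is the fiber product over $P$ of $r$ line bundles and a
$\mathbf G_m$-torsor, so $U\to B$ is smooth with integral fibers. Let
$\tau$ be the canonical section of $\OO_B(X)$, and define
\[
 W=\{\varphi(s_1^{m_1}\cdots s_r^{m_r})=\tau\}\subseteq U.
\]
This equation is nonzero on every fiber of $U\to B$. Therefore
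$q\colon W\to B$ is flat, of some constant relative dimension $n$. The
canonical sections of the bundles $\OO(D_i)$ and the equality
$g^*X=\sum m_iD_i$ lift $Z'\to P$ to a closed immersion
$j\colon Z'\to W$. With $W_i=W\cap\{s_i=0\}$ we obtain the following
diagram, in which the left square is Cartesian.
\[
\xymatrix@M+0.2em{
 D_i\ar[r]\ar[d] & W_i\ar[r]\ar[d] & X\ar[d]\\
 Z'\ar[r]^-{j} & W\ar[r]^-{q} & B
}
\]

\subsection{The normal bundle}

\begin{lemma}\label{lem:normal}
The immersion $j$ is regular of codimension $d+n-\dim Z$, and its normal
bundle $E$ is nef on $D$.
\end{lemma}

\begin{proof}
Since $m_i\ge1$, the subscheme $W_i\subseteq U$ is defined by the
regular sequence $s_i,\tau$. It is thus smooth over $X$ and a Cartier
divisor in $W$, so $W$ is regular along $W_i$. Every closed point of
$Z'$ lies on some $W_i$. Hence $W$ is regular at all points of $Z'$, and
$j$ is a regular immersion. Its codimension is read off at a closed
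point.

The natural map from $E^\vee|_{D_i}$ to the conormal bundle of $D_i$ in
$W_i$ is a surjection of vector bundles of the same rank. Therefore
$E|_{D_i}=N_{D_i/W_i}$, and the rest of the argument takes place among
smooth $k$-varieties.

Put $P_X=X\times\PP^{n_0}\times\dots\times\PP^{n_r}$. The map
$p\colon W_i\to P_X$ is the fiber product of the $\mathbf G_m$-torsor
and the line bundles $L_l$ with $l\ne i$. Let $\Delta\subseteq W_i$ be
the union of the divisors $s_l=0$ for $l\ne i$. The Euler vector fields
of these $r$ factors give an exact sequence
\[
 0\longrightarrow\OO_{W_i}^{\,r}\longrightarrow T_{W_i}(-\log\Delta)
 \longrightarrow p^*T_{P_X}\longrightarrow0.
\]
Since $T_{P_X}$ is nef, the middle term is nef on $D_i$. It now suffices
to show that
\begin{equation}\label{eq:surj}
 T_{W_i}(-\log\Delta)|_{D_i}\longrightarrow N_{D_i/W_i}
\end{equation}
is surjective. Let $z\in D_i$ be a closed point, and let
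$J=\{l\ne i\mid z\in D_l\}$. The image of the logarithmic tangent space
in $T_zW_i$ is the common kernel of the forms $ds_l$ with $l\in J$.
Since $D$ has strict normal crossings, these forms are linearly
independent on $T_zD_i$. So their common kernel and $T_zD_i$ together
span $T_zW_i$, and \eqref{eq:surj} is surjective at $z$.
\end{proof}

\subsection{Intersection numbers on the blowup}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Suppose first that $Z\subseteq X$, so that only (1) is at issue. The
projection formula gives
$\chi_B(\OO_Y,\OO_Z)=\chi_X([\LL i^*\OO_Y][\OO_Z])$. The class
$[\LL i^*\OO_Y]$ is $[\OO_{Y\cap X}]$ if $Y\not\subseteq X$, and it is
$-t[\OO_Y]$ otherwise. In both cases it is supported in dimension at
most $\dim Y-1$. As $\dim Y-1+\dim Z<\dim X$, the Riemann--Roch theorem
on $X$ gives zero.

Now let $Z\not\subseteq X$ and $\dim Y+\dim Z\le d$. We use induction on
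$\dim Z$ and the notation of \S\ref{ss:W}. Let $\delta$ be the degree of
the alteration. In $G_0(Z)$, the class
$[\RR g_*\OO_{Z'}]-\delta[\OO_Z]$ is a combination of classes of
integral subschemes of smaller dimension. By induction these have
intersection number zero with $Y$. The projection formula and the
flatness of $q$ now give
\[
 \delta\cdot\chi_B(\OO_Y,\OO_Z)=\chi_B(\OO_Y,\RR g_*\OO_{Z'})
 =\chi_W(\OO_{q^{-1}Y},\OO_{Z'}).
\]
The scheme $q^{-1}Y$ meets $Z'$ only inside $D$. Its local rings there
have dimension at most
\[
 \dim Y+n\le d+n-\dim Z=\rank E,
\]
and the inequality is strict in case (1). Both assertions follow from
Lemma~\ref{lem:normal} and Proposition~\ref{prop:cone}.
\end{proof}

\section{Passage to the tangent cone}

We continue to assume \eqref{eq:nef}. Let $L$ be a finite $R$-module
with an $\m$-stable filtration. Its Rees module defines a coherent sheaf
$\widetilde L$ on $B$. This sheaf agrees with $L$ on $B\setminus X$ and
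has no nonzero subsheaf supported on $X$. Hence $\LL i^*\widetilde L$ is
the sheaf defined by $\gr L$. If $\dim L=0$, then $\widetilde L=0$.
Otherwise $\dim\Supp\widetilde L=\dim L$.

We always give $N$ the $\m$-adic filtration. If $M$ has a strict
resolution, we give $M$ the filtration induced by a chosen one, and
otherwise the $\m$-adic filtration.

\begin{lemma}\label{lem:gamma}
Let $M$ have finite projective dimension. There is a class
$\gamma\in K(X)$ with the following properties.
\begin{enumerate}
\item $t\gamma=[\gr M]-\rank M$.
\item If $\dim M<d$, then for every admissible pair $(M,N)$,
\[
 \chi^R(M,N)=\chi_B(\widetilde M,\widetilde N)
 +\chi_X\bigl(\gamma\,[\gr N]\bigr).
\]
\item If $M$ has a strict resolution, then $\gamma\in\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be a finite free resolution of $M$, and put
$\Sigma=X\cup\Supp\widetilde M$. The homology of $\pi^*F$ is supported
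on $\Sigma$, and $\pi^*F$ resolves $\widetilde M$ away from $X$. By the
localization sequence there is a class $\gamma\in G_0(X)=K_0(X)$ with
\begin{equation}\label{eq:gamma}
 [\pi^*F]=[\widetilde M]+i_*\gamma\quad\text{in }G_0(\Sigma).
\end{equation}
We have $[i^*\pi^*F]=\rank M$ and $\LL i^*i_*\gamma=-t\gamma$, so
restriction to $X$ gives (1).

If $\dim M<d$, then $\rank M=0$, so $\chi^R(M,-)$ vanishes on modules of
finite length. The cone of $N\to\RR\Gamma(B,\widetilde N)$ has
cohomology of finite length. Hence
$\chi^R(M,N)=\chi_B(\pi^*F,\widetilde N)$. Since
$\Sigma\cap\Supp\widetilde N\subseteq X$, we may pair \eqref{eq:gamma}
with $\widetilde N$, and (2) follows.

For (3), let $F$ be the chosen strict resolution. The filtration of $F$
gives a complex $\widetilde F$ on $B$, in which $R(-j)$ is replaced by
$\OO_B(jX)$. Its restriction to $X$ is defined by $\gr F$, so it is
exact in positive degrees. By Nakayama's lemma $\widetilde F$ is exact
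in positive degrees, and $H_0(\widetilde F)$ has no nonzero subsheaf
supported on $X$. The surjection $H_0(\widetilde F)\to\widetilde M$ is
therefore an isomorphism. For large $l$, both $\pi^*F$ and
$\widetilde F$ are subcomplexes of $\pi^*F\otimes\OO_B(lX)$. The terms
of the two quotient complexes are iterated extensions of sheaves
$\OO_X(s)$ with $s\in\ZZ$. So \eqref{eq:gamma} holds with $\gamma$ a
combination of the classes $(1+t)^s$, which lie in $\Lambda$ because $t$
is nilpotent.
\end{proof}

Write $\nu=[\gr N]$, let $\nu_0$ be its orthogonal projection to
$\Lambda$, and put
\[
 \varepsilon(M,N)=\chi_X\bigl(\gamma\,(\nu-\nu_0)\bigr).
\]

\begin{proposition}\label{prop:corrected}
Let $R$ be geometric with algebraically closed residue field, and let
$(M,N)$ be admissible with $a<d$ and $a+b\le d$. Then
$\chi^R(M,N)-\varepsilon(M,N)$ is zero if $a+b<d$, and it is at least
$e(M)e(N)/e(R)$ if $a+b=d$.
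\end{proposition}

\begin{proof}
By Lemma~\ref{lem:gamma}(2),
\[
 \chi^R(M,N)-\varepsilon(M,N)
 =\chi_B(\widetilde M,\widetilde N)+\chi_X(\gamma\nu_0).
\]
In the Grothendieck group of its support, the class of $\widetilde M$ is
a nonnegative combination of $a$-dimensional integral subschemes not
contained in $X$, plus classes of smaller dimension. The analogous
statement holds for $\widetilde N$. By Theorem~\ref{thm:blowup}, the
first summand is nonnegative, and it is zero if $a+b<d$.

It remains to show that $\chi_X(\gamma\nu_0)$ is zero for $a+b<d$ and is
$e(M)e(N)/e(R)$ for $a+b=d$. If $b=0$, then $a+b<d$ and $\nu_0=0$. If
$b\ge1$, Lemma~\ref{lem:lambda} gives
\[
 \nu_0=\frac{e(N)}{e(R)}\,t^{d-b}u\qquad\text{with }u\in1+t\Lambda.
\]
For $b<d$, Lemma~\ref{lem:gamma}(1) yields
\[
 \chi_X(\gamma\nu_0)
 =\frac{e(N)}{e(R)}\,\chi_X\bigl(t^{d-b-1}u\,[\gr M]\bigr).
\]
This has the required value by \eqref{eq:hilbert} if $a\ge1$, and it is
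zero if $a=0$. For $b=d$ we have $a=0$ and $t\gamma=0$, so
$\chi_X(\gamma\nu_0)=\chi_X(\gamma)\,e(N)/e(R)$. Finally,
Lemma~\ref{lem:gamma}(2) for the pair $(M,R)$ shows that
$\chi_X(\gamma)=\ell(M)=e(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a flat local map from $R$ to a complete Noetherian local ring
with residue field $\bar k$ and maximal ideal generated by $\m$. Base
change preserves the hypotheses and all the numbers involved. So we may
assume that $R$ is complete and $k=\bar k$.

Next apply Lemma~\ref{lem:approx}. By part (2) of that lemma, conditions
\eqref{eq:nef} and (a) are preserved, as are the dimensions and
multiplicities. In case (b), take $F$ strict and $n$ larger than all
differences of the shifts in $F$. Then $F'$ is filtered by the same
shifts and $\gr F'\cong\gr F$, so (b) is preserved too. We may thus
assume that $R$ is geometric with algebraically closed residue field.

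Suppose that $a+b\le d$. If $a=d$, then $b=0$ and
\[
 \chi^R(M,N)=\rank(M)\,\ell(N)=e(M)e(N)/e(R).
\]
If $a<d$, then $\varepsilon(M,N)=0$, because $\nu=\nu_0$ in case (a) and
$\gamma\in\Lambda$ in case (b). Proposition~\ref{prop:corrected} now
gives vanishing and the lower bound.

Suppose finally that $a+b>d$, so that $b\ge1$. Replacing $N$ by
$N/H^0_\m(N)$ changes neither $b$ nor $\nu$. Choose a superficial
element $x\in\m$ for $N$; it is a nonzerodivisor on $N$. Then
$N_1=N/xN$ has dimension $b-1$, and
\begin{equation}\label{eq:cut}
 [\gr N_1]=(1-[\OO(-1)])\,\nu,\qquad
 \chi^R(M,N_1)=\chi^R(M,N)-\chi^R(M,N)=0.
\end{equation}
In particular $(M,N_1)$ again satisfies (a) or (b). Repeating this step,
we reach such a pair with complementary dimensions and multiplicity
zero. This contradicts the lower bound.
\end{proof}

\section{Ordinary double points}

\begin{proof}[Proof of Theorem~\ref{thm:odp}]
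We may assume that $k$ is algebraically closed. A smooth quadric is a
flag variety, so \eqref{eq:nef} holds, and $e(R)=2$. If $\dim X=d-1$ is
odd, the rational Chow ring of $X$ is spanned by the powers of the
hyperplane class $h$. If $\dim X$ is even, one further class is needed,
namely the difference of the two families of maximal linear subspaces,
and this class is killed by $h$. Applying the Chern character we get
\[
 t\,K(X)\subseteq\Lambda\quad\text{for all }d,\qquad
 K(X)=\Lambda\quad\text{for even }d.
\]
So condition (a) of Theorem~\ref{thm:main} holds for even $d$. If $N$
has finite projective dimension, the proof of Lemma~\ref{lem:gamma}(1),
applied to $N$ with its $\m$-adic filtration, gives
$[\gr N]\in\rank N+tK(X)\subseteq\Lambda$. Hence (a) holds in this case
as well. The remaining case is condition (b).

For the dimension inequality, let $(M,N)$ be any admissible pair with
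$a+b>d$. The module $N_1$ in \eqref{eq:cut} has its class in
$tK(X)\subseteq\Lambda$. Thus Theorem~\ref{thm:main} applies to
$(M,N_1)$. But $a+\dim N_1\ge d$ and $\chi^R(M,N_1)=0$, which that
theorem excludes.
\end{proof}

\begin{remark}
For a geometric ordinary double point of odd dimension with $k=\bar k$,
Proposition~\ref{prop:corrected} also covers the pairs that
Theorem~\ref{thm:odp} leaves out. Here $\Lambda$ has codimension one in
$K(X)$, so $\varepsilon(M,N)$ is a number depending only on $M$ times a
number depending only on $N$. Once this product is subtracted, vanishing
and positivity both hold. In the example of \cite{DHM} it accounts for
the whole multiplicity $-1$.
\end{remark}

\begin{example}
Let $f\in(x_0,\dots,x_4)^2$, and consider
\[
 R=\ZZ_p[[x_0,\dots,x_4]]/(p-f,\ x_0^2+x_1x_2+x_3x_4).
\]
This is an ordinary double point of dimension four for every prime $p$.
The quotient $N=R/(x_0,x_1,x_3)$ is regular of dimension two and has
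infinite projective dimension over $R$. Theorem~\ref{thm:odp} gives
$\chi^R(M,N)\ge e(M)/2$ for every two-dimensional $M$ such that $(M,N)$
is admissible, whether or not $M$ is Cohen--Macaulay. For
$M=R/(x_2,x_4)$ we have $e(M)=2$ and $\chi^R(M,N)=1$. So the bound is
attained, and the denominator $e(R)$ is necessary.
\end{example}

\end{document}
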